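\documentclass[11pt,twoside,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amssymb,amsmath}

\newcommand{\pa}{\partial}
\newcommand{\opa}{\overline\pa}
\newcommand{\ol}{\overline}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\begin{document}

{\LARGE \centerline{On continuous Levi-flat hypersurfaces}
\centerline{and the nef cone of a K\"ahler manifold}}
\vspace{0.8cm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that a compact K\"ahler manifold of dimension $\geq 3$ containing a compact Levi-flat real hypersurface carries a nonzero nef class $\alpha$ with $\alpha^3=0$. The hypersurface is only assumed to be continuous, and no curvature condition is imposed. It follows that such hypersurfaces do not exist if $h^{1,1}=1$, or in irreducible hyperk\"ahler manifolds of dimension $\geq 6$. In a Fano manifold, all of them come from fibrations over curves or surfaces.
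\end{abstract}

\section{Introduction}

Levi-flatness can be expressed without derivatives: one asks that a real hypersurface be a union of complex hypersurfaces. Let $X$ be a connected complex manifold of dimension $n$. A nonempty compact set $\Lambda\subset X$ is a {\it lamination by complex hypersurfaces} if it is partitioned into connected, injectively immersed complex hypersurfaces, the leaves, with the following property. Each point of $\Lambda$ is the origin of holomorphic coordinates $(z,w)$ in which a neighborhood of the point in $\Lambda$ is covered by pairwise disjoint graphs
$$L_a=\lbrace w=\varphi_a(z),\ z\in\mathbb{B}\rbrace,\qquad a\in K.$$
Here $\mathbb{B}\subset\C^{n-1}$ is a ball, $\varphi_a$ is holomorphic with $\vert\varphi_a\vert<1/10$, the value $a=\varphi_a(0)$ runs through a compact set $K\subset\C$, and each plaque $L_a$ is an open subset of a leaf. No regularity in $a$ is required.

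If $K$ can always be taken to be a Jordan arc having $0$ as an interior point, we call $\Lambda$ a {\it continuous Levi-flat hypersurface}. This includes all compact smooth or Lipschitz Levi-flat hypersurfaces.

Our main result is the following.

\begin{theorem}\label{main}\ \\
Let $X$ be a compact K\"ahler manifold of dimension $n\geq3$ that contains a continuous Levi-flat hypersurface. Then there is a nef class $\alpha\in H^{1,1}(X,\R)$ such that $\alpha\neq0$ and $\alpha^3=0$.
\end{theorem}

In particular there is no such hypersurface if $h^{1,1}(X)=1$. This covers Grassmannians and all smooth complete intersections of dimension $\geq3$ in projective space. There is also none in an irreducible hyperk\"ahler manifold of dimension $n\geq6$, since there every nonzero class satisfies $\alpha^{n/2}\neq0$ \cite{V}. For Fano manifolds we obtain a structure theorem.

\begin{theorem}\label{fano}\ \\
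Let $M$ be a continuous Levi-flat hypersurface in a Fano manifold $X$ of dimension $n\geq3$. Then there is a surjective holomorphic map $\pi:X\to Y$ with connected fibers onto a curve or a normal surface such that $M\cap\pi^{-1}(Y^\circ)$ is a union of fibers. Here $Y^\circ$ is the set of smooth points of $Y$ that are regular values of $\pi$.
\end{theorem}

The nonexistence of Levi-flat hypersurfaces in $\C\PP^n$, $n\geq3$, is due to Lins Neto \cite{LN} in the real-analytic case, to Siu \cite{S} in the smooth case, and to Cao and Shaw \cite{CS} in the Lipschitz case. Siu's method also applies to certain Hermitian symmetric spaces.

In general K\"ahler manifolds, the known obstructions assume some positivity along the hypersurface. Ohsawa \cite{O1} excluded real-analytic Levi-flat hypersurfaces with sufficiently pseudoconvex complement. Brunella \cite{Br} replaced this by positivity of the normal bundle, and his result was extended to smooth hypersurfaces in \cite{O2} and \cite{BI}. Brinkschulte's paper \cite{B}, which was our starting point, studies the same condition without the K\"ahler assumption.

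A continuous Levi-flat hypersurface has no differentiable defining function, and the $\opa$-methods of these papers are not available for it. We use harmonic currents instead. They give the following statement on arbitrary laminations, from which both theorems will be deduced.

\begin{theorem}\label{lam}\ \\
Let $\Lambda$ be a lamination by complex hypersurfaces, without compact leaves, in a compact K\"ahler manifold $X$ of dimension $n\geq3$. Then $\Lambda$ directs a nonzero positive $\pa\opa$-closed $(1,1)$-current $T$ whose class $\alpha$ is nef and satisfies $\alpha^3=0$. Moreover, one of the following holds.
\begin{enumerate}
\item[(i)] $T$ is closed and $\alpha^2=0$.
\item[(ii)] $\alpha^2\neq0$, and there is a nonzero square integrable $(2,0)$-form $\sigma$ on $X$ with $\opa\sigma=-\pa T$ and $\sigma\wedge\sigma=0$. In particular $\sigma$ is holomorphic outside $\Lambda$.
\end{enumerate}
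\end{theorem}

The intersection theory of harmonic currents, including the form $\sigma$ and its finite energy, was introduced by Forn\ae ss and Sibony \cite{FS}. For laminations of $\C\PP^2$ they proved that the self-intersection vanishes, assuming either $\mathcal{C}^1$ regularity or finite transverse energy. Lipschitz laminations of K\"ahler surfaces are treated in \cite{PG} and \cite{DNS}, and the latter paper also proves nefness in dimension two; see \cite{DNN} for a recent extension. Kaufmann \cite{K} proved the vanishing of the self-intersection for diffuse closed currents directed by Lipschitz laminations in any dimension, which gives (i) in the Lipschitz case.

The next example shows that case (ii) occurs, and that the fibration of Theorem \ref{fano} need not exist on a general projective manifold. Let $\Gamma\subset \mathrm{PSL}_2(\R)^{n-1}$ be an irreducible, cocompact, torsion-free lattice, acting on $\C\PP^1$ through the first factor. With $\mathbb{H}$ the upper half-plane, put
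$$X=(\mathbb{H}^{n-1}\times\C\PP^1)/\Gamma,\qquad M=(\mathbb{H}^{n-1}\times\R\PP^1)/\Gamma.$$
The Levi foliation has no invariant transverse measure. All but countably many of its leaves are polydiscs, so they contain no compact subvariety of positive dimension.

We do not obtain a classification for arbitrary $X$. Our results also say nothing about $\C\PP^2$, because $\alpha^3=0$ is automatic on a surface.

\section{Sketch of the proof}

Garnett's theory provides a positive current $T$, directed by $\Lambda$, whose densities $h$ on the leaves are harmonic for the K\"ahler metric $\omega$. We regularize $T$ by the heat flow of $X$. The regularizations $T_t$ are almost positive, and Hodge theory then shows that $\pa T$ lies in the Sobolev space $W^{-1}$ (section 4).

Since the leaves are disjoint, $T_t$ should become orthogonal to every current carried by the leaves and dominated by $T$. For Lipschitz laminations this is easy. In general two leaves can approach each other at a doubly exponential rate, and the transverse measure is not known to have finite logarithmic energy. We therefore truncate the transverse potential by mass instead of by distance. An integration by parts then bounds the contribution of the motion of the leaves by that of the variation of $h$, which is controlled by $\pa T$ (section 5).

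The orthogonality is used three times. Applied to $T$, it computes $\alpha^2$. Applied to $\pa\opa T$, it shows that $T$ is $\pa\opa$-closed, in the manner of Siu's Bochner formula for harmonic maps; this needs $n\geq3$ (section 6). Finally, if $T$ is not closed, then $i\pa\log h\wedge\opa\log h\wedge T$ is a nonzero closed positive current orthogonal to $\alpha$. A Hodge index inequality on the leaves now forces $\alpha^3=0$ (section 7). Theorems \ref{main} and \ref{fano} are deduced in section 8.

\section{Preliminaries}

Until the end of section 7, $\Lambda$ is as in Theorem \ref{lam} and $\omega$ is a K\"ahler form on $X$. The operators $\nabla$, $\dv$ and $\Delta$ act along the leaves, for the induced metric. We fix finitely many charts as in the introduction and always work over slightly smaller balls. Constants $c>0$ and the constants implied by $\lesssim$ may change from line to line.

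For $a\neq b$ the function $v_{ab}=-\log\vert\varphi_b-\varphi_a\vert$ is pluriharmonic and $\geq1$. Harnack's inequality gives
\begin{equation}\label{harnack}
v_{ab}(z')\geq c\,v_{ab}(z),\qquad \vert\nabla v_{ab}\vert+\vert\nabla^2 v_{ab}\vert\lesssim v_{ab}.
\end{equation}
Hence every derivative of $\varphi_b-\varphi_a$ is $O(e^{-cv_{ab}})$, and
\begin{equation}\label{holder}
\vert\nabla(\varphi_b-\varphi_a)\vert\lesssim\vert\varphi_b-\varphi_a\vert^{1/2}.
\end{equation}
Landau's theorem \cite{H} states that a holomorphic function $g$ on the unit disc omitting $0$ and $1$ satisfies $\vert g'(0)/g(0)\vert\lesssim1+\vert\log\vert g(0)\vert\vert$. We apply it to $(\varphi_{b'}-\varphi_a)/(\varphi_b-\varphi_a)$ on complex lines and get
\begin{equation}\label{landau}
\vert\nabla v_{ab}-\nabla v_{ab'}\vert\lesssim1+\vert v_{ab}-v_{ab'}\vert.
\end{equation}

Let $\mathcal{E}$ be the space of functions on $\Lambda$ that are smooth along the leaves, with all leafwise derivatives continuous on $\Lambda$. A measure $\mu$ on $\Lambda$ is {\it harmonic} if $\int\Delta f\,d\mu=0$ for all $f\in\mathcal{E}$. By \cite{G} and \cite{C}, harmonic probability measures exist, and in a chart they have the form
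$$d\mu=h_a\,dV\,d\nu(a).$$
Here $dV$ is the volume of $L_a$, $h_a$ is a positive harmonic function on $L_a$ with $h_a(0)=1$, and $\nu$ is a finite measure on $K$. The functions $h_a^{\pm1}$ and their derivatives are uniformly bounded.

We fix an extremal harmonic probability measure $\mu$ and replace $\Lambda$ by its support, which is a union of leaves. Put
$$T=\int h_a[L_a]\,d\nu(a),\qquad \tau=\nabla\log h_a.$$
These are globally defined. The leaves are K\"ahler, so $i\pa\opa T\wedge\omega^{n-2}=0$. We also have $\dv\tau=-\vert\tau\vert^2$. If $Z$ is a measurable vector field tangent to the leaves, which is $\mathcal{C}^1$ along them with uniform bounds, a partition of unity gives
\begin{equation}\label{stokes}
\int_\Lambda(\dv Z+\langle\tau,Z\rangle)\,d\mu=0.
\end{equation}

The measure $\nu$ has no atoms. Otherwise some leaf would carry a positive integrable harmonic function. The leaf is not compact, so by Harnack's inequality this function would tend to $0$ at infinity, contradicting the maximum principle. Together with (\ref{harnack}) this yields
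\begin{equation}\label{diffuse}
\lim_{r\to0}\ \sup_{z,w}\ \nu\lbrace b\mid\vert\varphi_b(z)-w\vert\leq r\rbrace=0.
\end{equation}

We recall the criterion of Demailly and P\u{a}un \cite{DP}. A class $\alpha$ is nef if and only if $\int_Z\alpha\wedge\omega_1^{p-1}\geq0$ for every K\"ahler form $\omega_1$ and every irreducible analytic set $Z$ of any dimension $p\geq1$. We also note that for nef $\alpha$, the equality $\alpha^p\cdot\omega^{n-p}=0$ implies $\alpha^p=0$. Indeed, the classes $(\alpha+\varepsilon\omega)^p$ then contain positive forms whose mass tends to $0$.

\section{Regularization by the heat flow}

Let $\Box$ be the Hodge Laplacian of $X$ and $T_t=e^{-t\Box}T$. Write $T=i\theta\wedge\ol\theta\,\mu$, where $\theta$ is a $(1,0)$-form of constant length conormal to the leaves. Let $d=d(x,y)$ be the distance, let $\Pi$ be parallel transport from $y$ to $x$, and put $g_t=(4\pi t)^{-n}e^{-d^2/4t}$.

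The heat kernel on $(1,1)$-forms equals $g_t(\Pi+O(t+d^2))+O(t)$ for $d$ less than some small $\delta>0$, and it is $O(t)$ elsewhere \cite[Theorem 2.30]{BGV}. If $x=(z,w)$, the integral of $(t+d^2)g_t$ over the plaque $L_b$ is $O(e^{-c\vert\varphi_b(z)-w\vert^2/t})$. So (\ref{diffuse}) shows that, uniformly in $x\in X$ as $t\to0$,
$$T_t(x)=\int_{d<\delta}g_t(x,y)\,i\,\Pi\theta_y\wedge\ol{\Pi\theta_y}\,d\mu(y)+o(1).$$
This has two consequences. The first is that
\begin{equation}\label{almostpos}
T_t\geq-\varepsilon_t\omega,\qquad\varepsilon_t\to0.
\end{equation}
The second is that for every bounded measurable $(n-2,n-2)$-form $\Psi$ along the leaves,
\begin{equation}\label{pairing}
\Big\vert\int\Psi\wedge T\wedge T_t\Big\vert\lesssim J(t)+o(1),\quad
J(t):=\iint_{d<\delta}g_t\,\vert\theta_x\wedge\Pi\theta_y\vert^2d\mu(x)\,d\mu(y).
\end{equation}

Now expand $T=\alpha+\sum_{\lambda>0}S_\lambda$ in eigenforms of $\Box$, with $\alpha$ harmonic. We denote the class of $\alpha$ by the same letter. The K\"ahler identities give an orthogonal decomposition into real eigenforms,
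$$S_\lambda=R_\lambda+U_\lambda+V_\lambda.$$
Here $R_\lambda$ is $\pa\opa$-exact, $U_\lambda=\pa b_\lambda+\opa\,\ol{b_\lambda}$ for a $(0,1)$-form $b_\lambda\in\mathrm{Im}\,\opa^\ast$, and $\pa^\ast V_\lambda=\opa^\ast V_\lambda=0$.

\begin{prop}\label{hodge}\ \\
There is a constant $c_n\neq0$ such that
\begin{align}
\int T\wedge T_t\wedge\omega^{n-2}&=\alpha^2\cdot\omega^{n-2}-(n-2)!\sum_\lambda e^{-t\lambda}\big(\Vert U_\lambda\Vert^2+\Vert V_\lambda\Vert^2\big),\label{id1}\\
\int i\pa\opa T\wedge T_t\wedge\omega^{n-3}&=c_n\sum_\lambda\lambda e^{-t\lambda}\Vert V_\lambda\Vert^2.\label{id2}
\end{align}
Moreover $\sum(\Vert U_\lambda\Vert^2+\Vert V_\lambda\Vert^2)<\infty$, and $\pa T\in W^{-1}(X)$.
\end{prop}

{\it Proof.} Different eigenspaces are orthogonal for both pairings, so we fix $\lambda$ and drop it from the notation. We have $i\pa\opa S\wedge\omega^{n-2}=0$.

Let $\tr$ be the adjoint of multiplication by $\omega$. From $[\tr,\pa]=i\opa^\ast$ we get $\tr U=0$. For real $(1,1)$-forms,
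\begin{equation}\label{HR}
\int S_1\wedge S_2\wedge\omega^{n-2}=(n-2)!\,\big(\langle\tr S_1,\tr S_2\rangle-\langle S_1,S_2\rangle\big).
\end{equation}
Take $S_2=i\pa\opa f$. The left side vanishes for $S_1=S$ by hypothesis, and for $S_1=R$ and $S_1=U$ by Stokes' theorem. So it vanishes for $S_1=V$. Since $V$ is orthogonal to $i\pa\opa f$, the function $\tr V$ is orthogonal to all Laplacians. It is therefore constant, and it is zero because $\lambda>0$. Now (\ref{id1}) follows from (\ref{HR}) and Stokes' theorem.

The operator $\pa\opa$ annihilates $R$ and $U$. Hence
$$\int i\pa\opa S\wedge S\wedge\omega^{n-3}=\pm\int i\,\pa V\wedge\ol{\pa V}\wedge\omega^{n-3}.$$
The $(2,1)$-form $\pa V$ is primitive, because $\tr\pa V=\pa\tr V+i\opa^\ast V=0$. By the Hodge--Riemann relations, the last integral is a fixed nonzero multiple of $\Vert\pa V\Vert^2=\frac{\lambda}{2}\Vert V\Vert^2$. This proves (\ref{id2}).

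By (\ref{almostpos}), the left side of (\ref{id1}) is bounded below as $t\to0$. This gives the convergence of the series. Finally $\Vert\pa S_\lambda\Vert^2\leq\lambda\Vert U_\lambda+V_\lambda\Vert^2$, so $\pa T\in W^{-1}$. \hfill$\square$

\section{Vanishing of the self-intersection}

This section contains the main estimate of the paper.

\begin{prop}\label{key}\ \\
We have $J(t)\to0$ as $t\to0$.
\end{prop}

{\it Proof.} We first attach global functions to a point of $\Lambda$ and a nearby plaque. Let $(\chi_j)$ be a smooth partition of unity near $\Lambda$, with supports well inside the charts. If $x=(z,w)$ lies on the plaque $L_a$ of the $j$-th chart and $b\neq a$, put
$$u_j(x,b)=v_{ab}(z),\qquad h_j(x,b)=h_b(z).$$
Plaques passing close to $x$ correspond to each other in different charts. We identify them, and we absorb into $h_j$ the bounded density relating the transverse measures. From now on, $O(e^{-cu})$ includes the derivatives of order $\leq2$ along the leaves.

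Let $G_b$ be the quotient of the defining functions $w-\varphi_b(z)$ of the same plaque in two charts. It is holomorphic near $x$ and bounded away from $0$ and $\infty$. By (\ref{harnack}) we have $G_b-G_a=O(e^{-cu_j})$ away from the two plaques, and hence near $x$ by the maximum principle. So $u_{j'}-u_j$ is, up to $O(e^{-cu_j})$, a function of $x$ alone. Likewise, the vertical projections $L_a\to L_b$ of two charts agree, and are isometries, up to $O(e^{-cu_j})$.

We set
$$u=\sum\chi_ju_j,\qquad H=\vartheta(u)\sum\chi_jh_j.$$
Here $0\leq\vartheta\leq1$ is a fixed cut-off function, equal to $1$ near $+\infty$, which discards the plaques that are not close to $x$. In the $j$-th chart we then have
\begin{equation}\label{compare}
u=u_j+s_j(x)+O(e^{-cu}),\qquad H=h_j+O(e^{-cu}),
\end{equation}
where $s_j$ is bounded together with its leafwise derivatives. As $u_j$ is pluriharmonic and $h_b$ is harmonic, it follows that
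\begin{equation}\label{bounds}
\vert\nabla u\vert\lesssim u,\qquad\vert\Delta u\vert\lesssim1,\qquad\vert\nabla H\vert\lesssim1,\qquad\vert\Delta H\vert\lesssim e^{-cu}.
\end{equation}
Also, (\ref{landau}) remains true for $u$.

Let $k(v)=(1+e^{-2v})^{-2}$. Then $0<k'\leq4k$, and $k'$ is comparable to $\min(e^{4v},e^{-2v})$. For $x\in\Lambda$ and $\ell\geq0$ we define the following quantities, where $k$ and $k'$ are evaluated at $u-\ell$ and the integration is in $b$:
$$m=\int kH\,d\nu,\qquad\rho=\int k'H\,d\nu,\qquad E=\int k'\vert\nabla u\vert^2H\,d\nu,$$
$$A=\int k'H\,\nabla u\,d\nu,\qquad B=\int k\,\nabla H\,d\nu.$$
Thus $m$ is the transverse mass within distance about $e^{-\ell}$ of $x$. We have $\pa_\ell m=-\rho$ and $\nabla m=A+B$. The field $A$ comes from the motion of the plaques, and $B$ from the variation of their densities.

By (\ref{diffuse}), $m\to0$ uniformly as $\ell\to\infty$. Since $\Lambda$ is the support of $\mu$, we have $m\gtrsim e^{-4\ell}$. This implies $\vert B\vert\lesssim m$, because $\vert\nabla H\vert\lesssim H$ except where $u$ is bounded.

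Next we reduce the proposition to an estimate for $E$. Let $t=r^2=e^{-2\ell}$. Take $x\in L_a$ and $y\in L_b$ lying over $z$ and $z'$, and put $f=\varphi_b-\varphi_a$. Then
$$d(x,y)\gtrsim\vert z-z'\vert+\vert f(z)\vert,\qquad\vert\theta_x\wedge\Pi\theta_y\vert\lesssim\vert\nabla f(z)\vert+\vert f(z)\vert+\vert z-z'\vert.$$
Also $\vert\nabla f\vert\lesssim\vert f\vert(1+\vert\nabla u\vert)$. So the integral of $g_t\vert\theta_x\wedge\Pi\theta_y\vert^2$ over $y\in L_b$ is at most a constant times
$$r^{-2}e^{-c\vert f\vert^2/r^2}\big(\vert\nabla f\vert^2+\vert f\vert^2+r^2\big)\lesssim k'(u-\ell)\vert\nabla u\vert^2+k(u-\ell).$$
Hence $J(t)\lesssim\int E(x,\ell)\,d\mu+o(1)$, and it suffices to show that this integral tends to $0$.

Fix $\ell_0$, and let $0<\eta<1/2$ be so small that $m(\cdot,\ell_0)>2\eta$. Choose a smooth function $\psi$ with $\psi=0$ on $[0,\eta]$ and $\psi(m)=m$ for $m\geq2\eta$. We may assume $\vert\psi^{(i)}(m)\vert\lesssim m^{1-i}$ for $i\leq3$, uniformly in $\eta$. We apply (\ref{stokes}) to
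$$Z=\int_{\ell_0}^\infty\big(\psi'(m)(A-B)-\psi(m)\tau\big)\,d\ell.$$
This is allowed, since the integrand vanishes for large $\ell$, uniformly in $x$. Using $\nabla m=A+B$ and $\dv\tau=-\vert\tau\vert^2$, we obtain
\begin{equation}\label{balance}
\int_\Lambda\int_{\ell_0}^\infty\big(\psi''(m)\vert A\vert^2+\psi'(m)\dv(A-B)\big)\,d\ell\,d\mu=\int_\Lambda\int_{\ell_0}^\infty F\,d\ell\,d\mu,
\end{equation}
where
$$F=F(m,B)=\psi''(m)\vert B\vert^2+2\psi'(m)\langle\tau,B\rangle.$$

The terms containing $\langle\nabla u,\nabla H\rangle$ cancel in $\dv(A-B)$. By (\ref{bounds}),
$$\dv(A-B)=-\pa_\ell E+\int k'H\Delta u\,d\nu-\int k\Delta H\,d\nu=-\pa_\ell E+O(\rho+e^{-c\ell}).$$
We integrate by parts in $\ell$ and use $\psi'(m(\cdot,\ell_0))=1$. Then (\ref{balance}) becomes
\begin{equation}\label{flux}
\int E(x,\ell_0)\,d\mu=\iint\psi''(m)(\rho E-\vert A\vert^2)+\iint F+O\big(\sup m(\cdot,\ell_0)+e^{-c\ell_0}\big),
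\end{equation}
with the double integrals as in (\ref{balance}).

The expression $\rho E-\vert A\vert^2$ is a variance, so it only involves differences of the gradients $\nabla u$. By (\ref{landau}),
\begin{align*}
0\leq\rho E-\vert A\vert^2&=\frac12\iint\vert\nabla u(x,b)-\nabla u(x,b')\vert^2\,(k'H)(b)\,(k'H)(b')\,d\nu\,d\nu\\
&\lesssim\rho\int k'\,(1+\vert u-\ell\vert^2)H\,d\nu.
\end{align*}
Where $\psi''(m)\neq0$ we have $m\leq2\eta$. Splitting the last integral at $\vert u-\ell\vert=\vert\log\eta\vert$, we see that it is then $O(\eta\log^2\eta)$. Moreover $\vert\psi''\vert\lesssim1/\eta$ and $\int_{\lbrace m\leq2\eta\rbrace}\rho\,d\ell\leq2\eta$. So the first term on the right of (\ref{flux}) is $O(\eta\log^2\eta)$.

By Lemma \ref{tail} below, the second term tends to $0$ as $\ell_0\to\infty$, uniformly in $\eta$. We conclude by letting first $\eta\to0$ and then $\ell_0\to\infty$. \hfill$\square$

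\begin{lemma}\label{tail}\ \\
As $\ell_0\to\infty$, the integral $\int_\Lambda\int_{\ell_0}^\infty F\,d\ell\,d\mu$ tends to $0$, uniformly in $\eta$.
\end{lemma}

{\it Proof.} We insert $\chi_j$ and work in the $j$-th chart. Let $\zeta\geq0$ be a cut-off function in this chart, equal to $1$ near the support of $\chi_j$. For fixed $z$, let $\nu_z$ and $\nu'_z$ be the images under $b\mapsto\varphi_b(z)$ of the measures
$$\zeta\,h_b(z)\,d\nu(b)\qquad\text{and}\qquad\zeta\,d_zh_b(z)\,d\nu(b).$$
These are measures on $\C$, the second being covector valued. We claim that
\begin{equation}\label{energy}
\int dz\int_\C\frac{\vert\widehat{\nu'_z}(\xi)\vert^2}{1+\vert\xi\vert^2}\,d\xi<\infty.
\end{equation}

Consider the measure $\nu'=\int\nu'_z\,dz$ on $\C^n$. Its components are linear combinations of the coefficients of $dz_p\wedge dw\wedge d\ol w$ in $\zeta\pa T$ and of their conjugates. So $\nu'\in W^{-1}(\C^n)$ by Proposition \ref{hodge}. Let $\xi'$ be the variable dual to $z$. The derivatives of $\varphi_b$ and $h_b$ are uniformly bounded. By nonstationary phase, $\widehat{\nu'}(\xi',\xi)$ therefore decays rapidly in a region $\vert\xi'\vert\geq C(1+\vert\xi\vert)$. Outside this region, $1+\vert\xi\vert^2$ is comparable to $1+\vert\xi\vert^2+\vert\xi'\vert^2$. Now (\ref{energy}) follows from Plancherel's theorem in $z$.

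Let $r=e^{-\ell}$, $r_0=e^{-\ell_0}$, $\Phi(w)=(1+\vert w\vert^2)^{-2}$ and $\Phi_r=\Phi(\cdot/r)$. Then $k(u_j-\ell)=\Phi_r(\varphi_b-\varphi_a)$. Put $m_r=\Phi_r\ast\nu_z$ and $B_r=\Phi_r\ast\nu'_z$, so that $\vert B_r\vert\lesssim m_r$. At a point $x=(z,w)\in\Lambda$ of the support of $\chi_j$, (\ref{compare}) gives
$$m(x,\ell+s_j(x))=m_r(w)+O(r^c),\qquad B(x,\ell+s_j(x))=B_r(w)+O(r^c),$$
where vectors and covectors are identified by the metric of the leaf. On a cone $\vert B\vert\leq Cm$ the function $F$ is Lipschitz and $O(m)$, uniformly in $\eta$. So, up to an error that tends to $0$ with $r_0$, the quantity to be estimated is
\begin{equation}\label{local}
\int_0^{r_0}\frac{dr}{r}\int\chi_jF(m_r,B_r)\,d\mu.
\end{equation}

Fix $z$ and define, for functions $G$ on $\C$,
$$\Vert G\Vert_r^2=\sum_{i\leq2}r^{2i-2}\int_\C\vert D^iG\vert^2,\qquad N(r)^2=r^2\int_\C\frac{\vert\widehat{\nu'_z}(\xi)\vert^2}{(1+r^2\vert\xi\vert^2)^2}\,d\xi.$$
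All derivatives of $\Phi$ are $O(\Phi)$. Hence $\widehat\Phi$ decays rapidly and $\vert D^im_r\vert\lesssim r^{-i}m_r$. Plancherel's theorem gives
$$\Big\vert\int G\,d\nu'_z\Big\vert\lesssim N(r)\Vert G\Vert_r,\qquad\Vert B_r\Vert_r\lesssim N(r).$$

For the first term of $F$, tile $\C$ by squares $Q$ of side $r$. On $Q$ we have $m_r\gtrsim\nu_z(Q)$. Since $\vert\psi''(m_r)\vert\lesssim1/m_r$, the Sobolev inequality gives
$$\int\vert\psi''(m_r)\vert\,\vert B_r\vert^2\,d\nu_z\lesssim\sum_Q\sup_Q\vert B_r\vert^2\lesssim\Vert B_r\Vert_r^2\lesssim N(r)^2.$$

The second term of $F$ contributes a finite sum of integrals
$$\int\Gamma\,\psi'(m_r)\,B_{r,p}\,d\nu'_{z,q}.$$
Here $p$ and $q$ label components, and $\Gamma$ is built from $\chi_j$ and the metric of the plaque through $(z,w)$. By (\ref{holder}), $\Gamma$ is bounded and uniformly H\"older continuous of exponent $1/2$ in $w$. We extend it to $\C$ and mollify it at scale $r$, which changes the integral by $O(r^{1/2})$. The derivatives of order $i\leq2$ of the mollified $\Gamma$ and of $\psi'(m_r)$ are $O(r^{-i})$. Therefore each integral is $O(N(r)^2+r^{1/2})$.

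Integrating in $r$ and $z$, we find that (\ref{local}) is bounded by a constant times
$$r_0^{1/2}+\int dz\int_\C\frac{r_0^2\,\vert\widehat{\nu'_z}(\xi)\vert^2}{1+r_0^2\vert\xi\vert^2}\,d\xi.$$
This tends to $0$ by (\ref{energy}) and dominated convergence. \hfill$\square$

\section{A nef class}

\begin{prop}\label{nef}\ \\
The current $T$ is $\pa\opa$-closed, and $\alpha$ is nonzero and nef. There is a $(2,0)$-form $\sigma\in L^2$ such that $T+\sigma+\ol\sigma$ is closed and represents $\alpha$. Moreover
\begin{equation}\label{square}
\alpha^2\cdot\omega^{n-2}=2(n-2)!\,\Vert\sigma\Vert^2,
\end{equation}
and $\sigma=0$ if and only if $T$ is closed.
\end{prop}

{\it Proof.} We have $i\pa\opa T=h^{-1}i\pa\opa h\wedge T$, and the leafwise form $h^{-1}i\pa\opa h$ is bounded. By (\ref{pairing}) and Proposition \ref{key}, the left side of (\ref{id2}) tends to $0$. So every $V_\lambda$ vanishes and $\pa\opa T=0$. Equivalently, $h_a$ is pluriharmonic for $\nu$-almost every $a$.

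It follows that $T_t-\alpha\in\mathrm{Im}\,\pa+\mathrm{Im}\,\opa$. For every closed current $\Theta$ of bidimension $(1,1)$ we thus have
\begin{equation}\label{class}
\int\Theta\wedge\alpha=\int\Theta\wedge T_t.
\end{equation}
If $\Theta$ is positive, this number is $\geq0$ by (\ref{almostpos}). Taking $\Theta=[Z]\wedge\omega_1^{p-1}$, we see that $\alpha$ is nef. It is nonzero because $\alpha\cdot\omega^{n-1}=\int T\wedge\omega^{n-1}>0$.

Put $\sigma=\sum\pa\,\ol{b_\lambda}$. Since $\pa^\ast b_\lambda=\opa^\ast b_\lambda=0$, we have $\Vert\pa b_\lambda\Vert=\Vert\opa b_\lambda\Vert$. Hence $2\Vert\sigma\Vert^2=\sum\Vert U_\lambda\Vert^2<\infty$. The current
$$T+\sigma+\ol\sigma=\alpha+\sum_\lambda\big(R_\lambda+d(b_\lambda+\ol{b_\lambda})\big)$$
is closed and represents $\alpha$. In particular $\opa\sigma=-\pa T$. If $\pa T=0$, then $\sigma$ is holomorphic and $\pa$-exact, hence zero. The converse is clear.

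Finally, the left side of (\ref{id1}) tends to $0$ by (\ref{pairing}) and Proposition \ref{key}. This gives (\ref{square}). \hfill$\square$

\section{The cube of the class}

If $T$ is closed, Proposition \ref{nef} gives $\alpha^2=0$, which is case (i) of Theorem \ref{lam}. Otherwise $\alpha^2\neq0$ and $\sigma\neq0$. The following proposition therefore completes the proof of that theorem.

\begin{prop}\label{cube}\ \\
Assume that $T$ is not closed. Then $\alpha^3=0$ and $\sigma\wedge\sigma=0$.
\end{prop}

{\it Proof.} For bounded measurable real $(1,1)$-forms along the leaves, put
$$q(\beta_1,\beta_2)=\int T\wedge\beta_1\wedge\beta_2\wedge\omega^{n-3}.$$
Then $q(\alpha,\alpha)=\alpha^3\cdot\omega^{n-3}$. Since $h$ is pluriharmonic, a partition of unity and integration by parts on the plaques give
\begin{equation}\label{exact}
q(i\pa\opa f,\beta)=0
\end{equation}
for $f\in\mathcal{E}$ and every bounded measurable $\beta$ that is smooth and closed along the leaves.

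Consider the leafwise form
$$\gamma=i\pa\log h\wedge\opa\log h=-i\pa\opa\log h.$$
It is bounded, closed, semipositive and of rank $\leq1$. So $q(\gamma,\gamma)=0$. Since $T$ is not closed, $q(\gamma,\omega)>0$. In a chart we have
$$\gamma\wedge T=i\pa\opa\int h_a\log h_a\,[L_a]\,d\nu(a),$$
so $\gamma\wedge T$ is a closed current. By (\ref{class}), (\ref{pairing}) and Proposition \ref{key},
$$q(\gamma,\alpha)=\lim_{t\to0}\int\gamma\wedge\omega^{n-3}\wedge T\wedge T_t=0.$$

Choose $s\in\R$ such that $\beta=\alpha-s\gamma$ satisfies $q(\beta,\omega)=0$. Then $q(\beta,\beta)=q(\alpha,\alpha)$, and the leafwise trace of $\beta$ has mean zero for $\mu$. By Lemma \ref{dense} below, there are $f_i\in\mathcal{E}$ such that the leafwise trace of $\beta_i=\beta+i\pa\opa f_i$ tends to $0$ in $L^2(\mu)$. On the leaves, which have dimension $n-1\geq2$, we have the pointwise inequality
$$\beta_i^2\wedge\omega^{n-3}\leq C(\tr\beta_i)^2\,\omega^{n-1}.$$
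Using (\ref{exact}) we get
$$\alpha^3\cdot\omega^{n-3}=q(\beta_i,\beta_i)\lesssim\Vert\tr\beta_i\Vert^2_{L^2(\mu)}\longrightarrow0.$$
As $\alpha$ is nef, this means $\alpha^3=0$.

The equality $\sigma\wedge\sigma=0$ is trivial for $n=3$, so let $n\geq4$. Put $\sigma_t=e^{-t\Box}\sigma$ and $P_t=T_t+\varepsilon_t\omega\geq0$. The form $P_t+\sigma_t+\ol\sigma_t$ is closed and represents $\alpha+\varepsilon_t\omega$. Therefore
$$(\alpha+\varepsilon_t\omega)^4\cdot\omega^{n-4}=\int\big(P_t^4+12P_t^2\wedge\sigma_t\wedge\ol\sigma_t+6\,\sigma_t^2\wedge\ol\sigma_t^2\big)\wedge\omega^{n-4}.$$
The three integrands are nonnegative, and the left side tends to $0$. Since $\sigma_t\to\sigma$ in $L^2$, Fatou's lemma gives $\sigma\wedge\sigma=0$. \hfill$\square$

The next lemma is a form of Garnett's ergodic theorem \cite{G}. We include the short argument.

\begin{lemma}\label{dense}\ \\
The space $\Delta\mathcal{E}$ is dense in the space of functions of mean zero in $L^2(\mu)$.
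\end{lemma}

{\it Proof.} Let $g\in L^2(\mu)$ be real and orthogonal to $\Delta\mathcal{E}$. We must show that $g$ is constant. Testing against products of a smooth function of $z$ and a continuous function of $a$ shows that $gh_a$ is harmonic on almost every plaque. Then $\vert g\vert h_a$ is subharmonic, so $\int\vert g\vert\,\Delta f\,d\mu\geq0$ for all nonnegative $f\in\mathcal{E}$.

Adding constants to $\pm f$, we see that this integral vanishes for every $f\in\mathcal{E}$. Hence $\vert g\vert h_a$ is harmonic too, and $g$ does not change sign on almost every plaque. The same applies to $g-s$ for each rational $s$, so $g$ is constant on almost every plaque. The restriction of $\mu$ to each set $\lbrace g>s\rbrace$ is therefore harmonic. Since $\mu$ is extremal, $g$ is constant. \hfill$\square$

\section{Levi-flat hypersurfaces and fibrations}

It remains to deal with compact leaves and with the Fano case.

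\begin{prop}\label{compact}\ \\
Let $D$ be a compact leaf of a continuous Levi-flat hypersurface $M$ in a compact K\"ahler manifold. Then the real class of $D$ is nef, nonzero and of square zero.
\end{prop}

{\it Proof.} $D$ is a locally flat submanifold of codimension one in the topological manifold $M$. By the collaring theorem \cite{Bro}, it has a neighborhood in $M$ that is an interval bundle over $D$. The boundary of a thin such bundle is a double cover of $D$. It lies in a tubular neighborhood of $D$ in $X$ and misses $D$. So the pull-back of the normal bundle of $D$ to this double cover has a continuous section without zeros. Hence the real class of $D$ restricts to zero on $D$, and its square vanishes. Nefness follows from the criterion of section 3. \hfill$\square$

{\it End of the proof of Theorem \ref{main}.} If the hypersurface has a compact leaf, apply Proposition \ref{compact}. If it has none, apply Theorem \ref{lam}. \hfill$\square$

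{\it Proof of Theorem \ref{fano}.} We use two standard facts \cite{De}. Fano manifolds are simply connected. By the cone and contraction theorems, each nef class on a Fano manifold has the form $\pi^\ast\kappa$, where $\pi:X\to Y$ is surjective with connected fibers, $Y$ is normal and projective, and $\kappa$ is a real ample class.

By the identity theorem, a leaf that contains an open piece of a compact irreducible analytic set contains all of it. In particular, a leaf contained in a proper analytic subset of $X$ is compact.

Given $\pi$ as above, with $p=\dim Y$, call a leaf {\it vertical} if $\pi$ has rank $<p$ on it. It suffices to check this on an open subset of the leaf. Over $Y^\circ$, the tangent spaces of a vertical leaf contain $\mathrm{Ker}\,d\pi$, so the leaf is a union of fibers there. We must therefore find $\pi$, with $p\leq2$, for which all leaves are vertical.

Let $\Lambda\subset M$ be a minimal set, that is, a minimal nonempty closed union of leaves. Either it is a compact leaf or it has no compact leaves. Let $\alpha=\pi^\ast\kappa$ be the class given by Proposition \ref{compact} or by Theorem \ref{lam}. Then $p\in\lbrace1,2\rbrace$. We claim that every leaf accumulating on $\Lambda$ is vertical.

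Suppose first that $\Lambda$ is a compact leaf $D$. Then $p=1$, and $\pi$ is constant on $D$. By adjunction $D$ is Fano, hence simply connected. By Reeb stability, a leaf that passes close enough to $D$ is compact and stays close to $D$. So $\pi$ is constant on it.

Suppose now that $\Lambda$ has no compact leaves. The support of $T$ is $\Lambda$. Representing $\kappa$ by a K\"ahler form, we have
$$\int T\wedge\pi^\ast\kappa^p\wedge\omega^{n-p-1}=\alpha^{p+1}\cdot\omega^{n-p-1}=0.$$
So the leaves of $\Lambda$ are vertical. Being noncompact, they meet $\pi^{-1}(Y^\circ)$ and contain smooth fibers. This forces $p=2$.

Fix such a fiber $F$. It is Fano by adjunction, hence simply connected. There are coordinates $(y_1,y_2)$ on $Y$ such that the leaf through $F$ contains the simply connected piece $\pi^{-1}\lbrace y_2=0,\ \vert y_1\vert<\varepsilon\rbrace$. A leaf $L$ that passes close enough to $F$ contains a small graph over a slightly smaller piece. On this graph, the level sets of $y_1\circ\pi$ for small values are compact, so $y_2\circ\pi$ is locally constant on them. Thus $L$ is vertical, and the claim is proved.

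Finally, let $\Lambda'$ be a second minimal set, with data $\alpha'$, $\pi'$, $p'$. It is disjoint from $\Lambda$, and it contains a subvariety whose class is a positive multiple of $(\alpha')^{p'}$. The class $\alpha$ is represented by a $\pa\opa$-closed current that vanishes near this subvariety. Hence
$$\alpha\cdot(\alpha')^{p'}\cdot\omega^{n-p'-1}=0,$$
which means that $\pi$ is constant on the smooth fibers of $\pi'$. The same holds with $\pi$ and $\pi'$ exchanged. So $p=p'$, and the two maps have the same fibers on a dense Zariski open set.

Consequently a noncompact leaf is vertical for $\pi$ if and only if it is vertical for $\pi'$. A compact leaf different from $\Lambda$ is itself such a minimal set $\Lambda'$. In that case $p=p'=1$, and the equality above shows that $\pi$ is constant on it. Since the closure of every leaf contains a minimal set, all leaves of $M$ are vertical for $\pi$. \hfill$\square$

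\end{document}
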